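\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Conv}{Conv}

\newcommand{\kk}{\Bbbk}
\newcommand{\s}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Cox rings of Calabi--Yau families are flat}
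\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mandel identified upper cluster algebras with Cox rings of certain log Calabi--Yau varieties. Assuming that theta functions span, he obtained bases for the sections of all line bundles. We show that two consequences of having such bases hold for arbitrary log canonical Calabi--Yau pairs in characteristic zero. First, in a family over a smooth base, the direct image of every line bundle is locally free. Second, the sections of every line bundle have a basis which diagonalizes all log canonical places at once. No ampleness, affineness, maximality of the boundary, or finite generation is needed. In particular, we get such bases on cluster varieties and their leaves without any spanning, rank, or symmetrizability hypothesis.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

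Gross, Hacking, and Keel \cite{GHK} realized cluster varieties as log Calabi--Yau varieties, and upper cluster algebras as their Cox rings. Mandel \cite{Man17} extended this to partial compactifications and to seeds that need not be skew-symmetrizable. Under a spanning hypothesis \cite[Assumption 4.1]{Man17}, he deduced that the theta functions of \cite{GHKK} give a basis of sections for every line bundle. Behind these results is the expectation that the whole Cox ring of a log Calabi--Yau pair should behave like that of a toric variety.

Two features of theta bases can be stated without scattering diagrams. They make the sections of each line bundle into a free module over the ring of coefficients. They are also \emph{valuatively independent} \cite{Man16,CMMM}: along a log canonical place, the order of a linear combination is the least order of its terms. Blum and Liu \cite{BL} recently used the minimal model program to construct valuatively independent bases for ample line bundles on Calabi--Yau pairs and for functions on affine Calabi--Yau varieties. A Cox ring also contains the sections of line bundles which are neither nef nor big, and it is often not finitely generated.

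We prove that both features hold in general. Theorem \ref{Free} says that if $f:(X,\Delta)\to S$ is a family of log canonical Calabi--Yau pairs over a smooth variety, then
\[
f_*\s{O}_X(L)\ \text{ is locally free for every Weil divisor } L \text{ on } X.
\]
Thus the relative Cox ring is flat, and we show that its fibers are reduced. This is not a consequence of cohomology and base change: $h^0(X_s,L)$ can jump, and the higher direct images need not be locally free. The statement fails for smooth families which are not Calabi--Yau (Example \ref{Sharp}).

Theorem \ref{Basis} says that $H^0(X,\s{O}_X(L))$ has a valuatively independent basis for every Weil divisor $L$ on every projective log canonical Calabi--Yau pair $(X,\Delta)$. It applies equally to the functions on $X\setminus\lfloor\Delta\rfloor$, affine or not. For a reduced anticanonical boundary with a zero-dimensional normal crossing stratum, Theorem \ref{Lattice} indexes the basis by lattice points of a Newton--Okounkov body. Theorem \ref{Cluster} gives the application to the spaces of \cite{Man17}.

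Theorems \ref{Free} and \ref{Basis} both come from a division theorem of Skoda type \cite{Sko}, Theorem \ref{Division}. Its proof follows the Koszul complex method of Ein and Lazarsfeld \cite{EL}, using Koll\'ar's vanishing theorem. The point is that on a Calabi--Yau pair every line bundle is an adjoint bundle, and the sections occurring in a given relation already supply the positivity needed to divide. The passage from flat Rees modules to adapted bases is taken from \cite{BL}. We do not use the minimal model program.

Our bases are unique only up to triangular changes. We do not identify them with the functions defined by broken lines, so we do not prove \cite[Assumption 4.1]{Man17} itself.

The following special cases were known before.

\begin{eg}
On a toric variety, the monomials of the homogeneous coordinate ring of \cite{Cox} give valuatively independent bases for all torus-invariant divisors.
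\end{eg}

\begin{eg}
If $L$ is ample, or if $\Delta$ is reduced and supports an ample divisor and we consider functions on $X\setminus\Delta$, then the existence statement of Theorem \ref{Basis} is \cite[Thms. 1.2 and 1.1]{BL}, respectively. That paper also treats polarized degenerations over $\kk(\!(t)\!)$, which we do not consider.
\end{eg}

\section{Volume forms and division}

We work over an algebraically closed field $\kk$ of characteristic zero.

\subsection{Places and admissible spaces}\label{Places}

Let $\s{K}$ be a finitely generated field over $\kk$ of transcendence degree $n$. By a {\bf place} of $\s{K}$ we mean a valuation $v=\ord_E$, where $E$ is a prime divisor on a normal variety with function field $\s{K}$. We write $E(g)$ for $\ord_E(g)$ and set $v(0)=\infty$. A place is {\bf over} a subring $R\subset\s{K}$ if it is non-negative on $R$. Such a place has a center on every model of $\s{K}$ which is proper over $\Spec R$.

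A {\bf volume form} is a nonzero element $\omega\in(\bigwedge^n\Omega_{\s{K}/\kk})^{\otimes m}$ for some $m\geq 1$. Its {\bf log discrepancy} at $v=\ord_E$ is
\[
A_\omega(v):=1+\tfrac1m\ord_E(\omega).
\]
If $X$ is a normal model and $\Delta:=-\frac1m\divi_X(\omega)$, then $K_X+\Delta\sim_{\bb{Q}}0$, and $A_\omega$ agrees with the usual log discrepancy $A_{X,\Delta}$ on places with a center on $X$. Every pair with $K_X+\Delta\sim_{\bb{Q}}0$ arises in this way. We call $\omega$ {\bf logarithmic} if $A_\omega\geq 0$ on all places. The places with $A_\omega(v)=0$ are then its {\bf lc places}. A projective {\bf log canonical Calabi--Yau pair} is a pair $(X,\Delta)$ as above with $X$ projective, $\Delta\geq 0$, and $\omega$ logarithmic.

We say that a subspace $V\subset\s{K}$ is {\bf admissible} for $\omega$ if
\begin{align}\label{Adm}
V=\{g\in\s{K}\mid v(g)\geq l(v)\text{ for all }v\in\s{E}\}
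\end{align}
for some function $l:\s{E}\to\bb{Z}$ on a set $\s{E}$ of places satisfying $A_\omega(v)\leq 1$. If the places in $\s{E}$ are over $R$, then $V$ is an $R$-module, and we call it {\bf admissible over $R$}. The basic example is $H^0(X,\s{O}_X(L))$ for a Weil divisor $L$ on a normal model with $\Delta\geq 0$, where $\s{E}$ is the set of prime divisors of $X$. The model need not be proper or separated.

\subsection{A vanishing theorem}

We will use the following form of Koll\'ar's vanishing theorem \cite{Kol86}, due to Ambro and Fujino.

\begin{thm}[{\cite[Thm. 6.3(ii)]{Fuj}}]\label{Vanishing}
Let $\rho:X\to S'$ and $S'\to S$ be projective morphisms of varieties, with $X$ smooth and $S$ affine. Let $B$ be a $\bb{Q}$-divisor on $X$ with simple normal crossing support and coefficients in $[0,1]$. Suppose that $P$ is a Cartier divisor such that $P-(K_X+B)$ is $\bb{Q}$-linearly equivalent to the pullback of a $\bb{Q}$-Cartier divisor on $S'$ which is ample over $S$. Then $H^i(S',\rho_*\s{O}_X(P))=0$ for all $i>0$.
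\end{thm}

\subsection{The division theorem}

Fix a volume form $\omega$ on $\s{K}$ and a finitely generated $\kk$-subalgebra $R\subset\s{K}$. We write $A$ for $A_\omega$.

\begin{thm}\label{Division}
Let $\f{a}\subset R$ be the ideal generated by nonzero elements $t_1,\ldots,t_k$, $k\geq 1$, and set $v(\f{a}):=\min_i v(t_i)$. Suppose that
\[
A(v)\geq k\,v(\f{a})\qquad\text{for every place $v$ over $R$.}
\]
Let $c_1,\ldots,c_r\in\s{K}$ be not all zero, let $q$ be a positive integer, and set $\psi(v):=\frac1q\min_j v(c_j)$. Suppose that $g\in\s{K}$ satisfies $v(g)\geq\psi(v)$ for every place $v$ over $R$, with strict inequality whenever $A(v)=k\,v(\f{a})>0$.

Then $g=\sum_i t_ib_i$ for elements $b_i\in\s{K}$ such that $v(b_i)>\psi(v)-1$ for every place $v$ over $R$ with $A(v)\leq 1$.
\end{thm}

\begin{proof}
We may assume $g\neq 0$. Let $S'\to S:=\Spec R$ be the blowup of $\f{a}$, so that $t_1,\ldots,t_k$ generate the relatively ample sheaf $\s{O}_{S'}(1)=\f{a}\s{O}_{S'}$. By resolution of singularities, there is a smooth model $X$ of $\s{K}$ with a projective morphism $\rho:X\to S'$ such that
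\[
\f{a}\s{O}_X=\s{O}_X(-F),\qquad \textstyle\sum_j c_j\s{O}_X=\s{O}_X(-G)
\]
for divisors $F$ and $G$, and such that the union of the supports of $F$, $G$, and $\Delta:=-\frac1m\divi_X(\omega)$ has simple normal crossings. Note that $\psi(v)=v(G)/q$.

Set $\Theta:=\Delta+G/q$. Its coefficient along a prime divisor $E$ is $1-A(E)+\psi(E)$. Let $Z$ be the sum of the prime divisors $E$ with $A(E)=0$ and $\psi(E)\in\bb{Z}$, and define
\[
P:=\lceil-\Theta\rceil+Z,\qquad B:=P+\Theta.
\]
The coefficients of $B$ lie in $[0,1]$, and $\lfloor B\rfloor=Z$.

We first check that
\begin{align}\label{gIn}
g\in H^0(X,\s{O}_X(P-kF)).
\end{align}
If $A(E)=0$, then $E(\f{a})=0$ and the coefficient of $E$ in $P$ is $-\lceil\psi(E)\rceil$. The required inequality along $E$ follows from $E(g)\geq\psi(E)$. If $A(E)>0$, consider
\[
\epsilon:=\bigl(E(g)-\psi(E)\bigr)+\bigl(A(E)-kE(\f{a})\bigr).
\]
Both summands are non-negative, and by hypothesis they do not both vanish. The coefficient of $E$ in $\divi(g)+P-kF$ is therefore $\lceil\epsilon-1\rceil\geq 0$. This proves \eqref{gIn}.

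The sheaf $\s{O}_X(-G)$ is generated by the $c_j$. Let $H$ be the zero divisor of a general linear combination of these sections. Each component of $F$ has $A>0$, so it is not a component of $Z$. By Bertini's theorem, for small rational $\delta>0$ the divisor $B':=B+H/q+\delta F$ has simple normal crossing support and coefficients in $[0,1]$. Since $K_X+\Delta\sim_{\bb{Q}}0$ and $H\sim-G$, we have
\[
P-jF-(K_X+B')\sim_{\bb{Q}}-(j+\delta)F.
\]
For $j\geq 0$, this is the pullback of a relatively ample $\bb{Q}$-divisor on $S'$. Put $\s{F}:=\rho_*\s{O}_X(P)$, so that $\s{F}(j)=\rho_*\s{O}_X(P-jF)$. Theorem \ref{Vanishing} gives $H^i(S',\s{F}(j))=0$ for all $i>0$ and $j\geq 0$.

The Koszul complex of the generating sections $t_1,\ldots,t_k$ of $\s{O}_{S'}(1)$ is locally split exact. Tensoring it with $\s{F}$ gives an exact sequence
\[
0\to\s{F}\to\s{F}(1)^{\oplus k}\to\cdots\to\s{F}(k-1)^{\oplus k}\to\s{F}(k)\to 0.
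\]
All of its terms are acyclic, so it remains exact on global sections. By \eqref{gIn}, we can write $g=\sum t_ib_i$ with $b_i\in H^0(X,\s{O}_X(P-(k-1)F))\subset H^0(X,\s{O}_X(P))$.

Finally, let $v$ be a place over $R$ with $A(v)\leq 1$. It has a center on $X$, and
\[
v(b_i)\geq-v(P)=\psi(v)+v(\Delta)-v(B)=\psi(v)-A(v)+A_{X,B}(v).
\]
We have $A_{X,B}(v)\geq 0$, so $v(b_i)>\psi(v)-1$ unless $A(v)=1$ and $A_{X,B}(v)=0$. But if $A_{X,B}(v)=0$, then the center of $v$ is a stratum of $Z$. Near the generic point of such a stratum we have $B=Z=\Delta$, by the normal crossing condition. Hence $A(v)=0$ in that case, and the proof is complete.
\end{proof}

\begin{cor}\label{Regular}
Let $t_1,\ldots,t_d\in R$ be nonzero elements such that $A(v)\geq v(t_1\cdots t_d)$ for every place $v$ over $R$. If $V$ is admissible over $R$, then multiplication by $t_{k+1}$ is injective on $V/(t_1,\ldots,t_k)V$ for $0\leq k<d$.
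\end{cor}

\begin{proof}
The case $k=0$ is clear. Let $k\geq 1$, and suppose that $t_{k+1}g=\sum_{i\leq k}t_ia_i$ with $g,a_i\in V$ and $g\neq 0$. We apply Theorem \ref{Division} with $\f{a}=(t_1,\ldots,t_k)$, $q=1$, and
\[
\psi(v)=\min\{v(g),v(a_1),\ldots,v(a_k)\}.
\]
We have $A(v)\geq k\,v(\f{a})+v(t_{k+1})$. If $A(v)=k\,v(\f{a})>0$, then $v(t_{k+1})=0$, and so
\[
v(g)\geq v(\f{a})+\min_i v(a_i)>\psi(v).
\]
The theorem thus gives $g=\sum t_ib_i$ with $v(b_i)>\psi(v)-1\geq l(v)-1$ for all $v\in\s{E}$, in the notation of \eqref{Adm}. Since $l(v)$ is an integer, $b_i\in V$.
\end{proof}

\section{Direct images and Cox rings in families}

Let $S$ be a smooth variety of dimension $d$. By a {\bf family of log canonical Calabi--Yau pairs} $f:(X,\Delta)\to S$ we mean a proper surjective morphism from a normal variety, together with a $\bb{Q}$-divisor $\Delta\geq 0$, such that the following hold over a neighborhood of each closed point $s\in S$:
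\begin{itemize}
\item $K_X+\Delta\sim_{\bb{Q}}0$;
\item there are local coordinates $t_1,\ldots,t_d$ at $s$ for which $(X,\Delta^{s})$ is log canonical, where $\Delta^{s}:=\Delta+f^*\divi(t_1\cdots t_d)$.
\end{itemize}
The second condition is satisfied if $f$ is smooth and $\Delta$ is a relative simple normal crossing boundary. More generally, it is satisfied by the locally stable families of \cite[\S 4]{Kol23}, whose special fibers may be singular or reducible.

Let $\Lambda$ be a finitely generated group of Weil divisors on $X$. As in \cite[\S 3]{Man17}, multiplication of rational functions makes
\[
\s{R}_\Lambda:=\bigoplus_{L\in\Lambda}f_*\s{O}_X(L)
\]
into a sheaf of $\Lambda$-graded $\s{O}_S$-algebras. We call it the {\bf relative Cox ring} associated to $\Lambda$.

\begin{thm}\label{Free}
Let $f:(X,\Delta)\to S$ be a family of log canonical Calabi--Yau pairs, and let $s\in S$ be a closed point.
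\begin{enumerate}
\item The sheaf $f_*\s{O}_X(L)$ is locally free for every Weil divisor $L$ on $X$.
\item For every $\Lambda$, the algebra $\s{R}_\Lambda$ is flat over $S$, and $\s{R}_\Lambda\otimes\kk(s)$ is reduced.
\item Let $L$ be Cartier. Suppose that some section of a positive multiple of $L$, defined over a neighborhood of $s$, does not vanish identically on any log canonical center of $(X,\Delta^s)$ contained in $X_s$. Then the map
\[
f_*\s{O}_X(L)\otimes\kk(s)\to H^0(X_s,\s{O}_X(L)|_{X_s})
\]
is injective.
\end{enumerate}
\end{thm}

\begin{proof}
After shrinking, we may assume that $S=\Spec R$, that $t_1,\ldots,t_d$ generate the ideal $\f{m}$ of $s$, and that both conditions above hold on all of $X$. We may also assume $d\geq 1$. Choose a volume form $\omega$ with $\divi_X(\omega)=-m\Delta$. Every place over $R$ has a center on $X$, so log canonicity says that
\begin{align}\label{lc}
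A_\omega(v)\geq v(t_1\cdots t_d)\geq d\,v(\f{m})
\end{align}
for all such places. Since $\Delta\geq 0$, each $V_L:=H^0(X,\s{O}_X(L))$ is admissible over $R$. It is finitely generated because $f$ is proper.

(1) If $V_L\neq 0$, Corollary \ref{Regular} shows that $t_1,\ldots,t_d$ is a regular sequence on $(V_L)_{\f{m}}$. This module has depth $d$ over the regular local ring $R_{\f{m}}$, so it is free by the Auslander--Buchsbaum formula.

(2) Flatness follows from (1). Since $\Lambda$ is torsion free, the nilradical of $\s{R}_\Lambda\otimes\kk(s)$ is homogeneous. So suppose that $0\neq g\in V_L$ satisfies $g^q=\sum t_ia_i$ with $a_i\in V_{qL}$. Put
\[
\psi(v)=\tfrac1q\min\{v(g^q),v(a_1),\ldots,v(a_d)\}.
\]
Then $v(g)\geq\psi(v)+v(\f{m})/q$, so Theorem \ref{Division} applies with $\f{a}=\f{m}$. For each prime divisor $E$ of $X$ we have $\psi(E)\geq-L_E$, where $L_E$ is the coefficient of $E$ in $L$. Hence the resulting $b_i$ lie in $V_L$, and $g\in\f{m}V_L$.

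(3) Let $h\in V_{qL}$ be the given section, and let $0\neq g\in V_L$ restrict to zero on $X_s$. Put $\psi(v)=\frac1q\min\{v(g^q),v(h)\}$. If $A_\omega(v)=d\,v(\f{m})>0$, then \eqref{lc} shows that the center of $v$ is a log canonical center of $(X,\Delta^s)$ contained in $X_s$. Therefore
\[
v(g)>-v(L)=v(h)/q\geq\psi(v).
\]
As in (2), Theorem \ref{Division} gives $g\in\f{m}V_L$.
\end{proof}

\begin{rmk}
For a smooth family of Calabi--Yau manifolds with $\Delta=0$, the hypothesis of (3) says only that $X_s$ is not contained in the relative stable base locus of $L$. The conclusion means that the complete linear systems on the general fibers have a well-defined limit on $X_s$, independent of the direction of approach.
\end{rmk}

\begin{eg}\label{Sharp}
Let $S=\bb{A}^d$, and let $[u:w]$ be coordinates on $\bb{P}^1$. On $S\times\bb{P}^1$, consider the extension
\[
0\to\s{O}(-2)\,y\to\s{G}\to\s{O}^{\oplus d}\to 0
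\]
in which the standard generators of $\s{O}^{\oplus d}$ lift to $x_i$ where $u\neq 0$, and to $x_i'=x_i+t_iy/(uw)$ where $w\neq 0$. The variety $X=\Proj\Sym\s{G}$ is smooth over $S$, and
\[
f_*\s{O}_X(1)=\ker\bigl((t_1,\ldots,t_d):\s{O}_S^{\oplus d}\to\s{O}_S\bigr).
\]
For $d=3$ this is not locally free, so (1) needs the Calabi--Yau condition.

For $d=2$, the section $yx_1(uwx_2+t_2y)=y(uwx_1'-t_1y)x_2'$ defines an anticanonical divisor $\Delta$ which restricts to the toric boundary of $X_0$. By inversion of adjunction \cite{Kaw}, we get a family of log canonical Calabi--Yau pairs near $0$. The sheaf $f_*\s{O}_X(1)$ is free, but its generator $t_2x_1-t_1x_2$ vanishes on $X_0$. So the extra hypothesis in (3) cannot be dropped.
\end{eg}

\section{Valuatively independent bases}

\subsection{Existence and uniqueness}

Let $\omega$ be a logarithmic volume form on $\s{K}$. A basis $\f{B}$ of a subspace $V\subset\s{K}$ is {\bf valuatively independent} if
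\[
v\Bigl(\sum_{b\in\f{B}}a_bb\Bigr)=\min\{v(b)\mid a_b\neq 0\}
\]
for every lc place $v$ and every nonzero finite linear combination with $a_b\in\kk$. Equivalently, each subspace $\{g\in V\mid v(g)\geq j\}$ is spanned by a subset of $\f{B}$.

\begin{lem}\label{Finite}
Every finite-dimensional admissible space $V$ has a valuatively independent basis.
\end{lem}

\begin{proof}
We first treat finitely many lc places $v_1,\ldots,v_r$. For $\lambda\in\bb{Z}^r$, let $F^\lambda:=\{g\in V\mid v_i(g)\geq\lambda_i\text{ for all }i\}$, and form the Rees module
\[
\wt{V}:=\bigoplus_{\lambda\in\bb{Z}^r}F^\lambda\,t^{-\lambda}\ \subset\ \s{K}(t_1,\ldots,t_r)
\]
over $R:=\kk[t_1,\ldots,t_r]$. It is finitely generated, since each $v_i$ takes finitely many values on $V\setminus\{0\}$.

Choose a smooth projective model $X$ of $\s{K}$ on which each $v_i$ is a divisor $E_i$ and $\Delta=-\frac1m\divi_X(\omega)$ has simple normal crossing support. Let $\wt{\omega}$ be the product of $\omega$ with $(dt_1\wedge\cdots\wedge dt_r)^{\otimes m}$. On $X\times\bb{A}^r$, the divisor $\Delta\times\bb{A}^r+\divi(t_1\cdots t_r)$ has simple normal crossing support and coefficients at most $1$. Hence $A_{\wt{\omega}}(w)\geq w(t_1\cdots t_r)$ for every place $w$ over $R$.

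We claim that $\wt{V}$ is admissible over $R$ for $\wt{\omega}$. Write $V$ as in \eqref{Adm}. Then $\wt{V}$ is cut out by three kinds of places over $R$.
\begin{itemize}
\item The prime divisors of $X\times\bb{G}_m^r$ which dominate $X$ have $A_{\wt{\omega}}=1$. An element is regular along all of them if and only if it is a Laurent polynomial $\sum g_\lambda t^{-\lambda}$ with $g_\lambda\in\s{K}$.
\item For $v=\ord_E\in\s{E}$, the divisor $E\times\bb{A}^r$ has $A_{\wt{\omega}}=A_\omega(v)\leq 1$. Its value on $\sum g_\lambda t^{-\lambda}$ is $\min_\lambda v(g_\lambda)$. Bounding these values below by $l(v)$ says that every $g_\lambda$ lies in $V$.
\item The exceptional divisor of the blowup of $E_i\times\{t_i=0\}$ has $A_{\wt{\omega}}=A_\omega(v_i)+1=1$. Its value on $\sum g_\lambda t^{-\lambda}$ is $\min_\lambda(v_i(g_\lambda)-\lambda_i)$. This is non-negative if and only if $v_i(g_\lambda)\geq\lambda_i$ for all $\lambda$.
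\end{itemize}
This proves the claim.

By Corollary \ref{Regular}, the Koszul complex of $t_1,\ldots,t_r$ on $\wt{V}$ has no higher homology, so $\Tor_1^R(\wt{V},\kk)=0$. The graded module $\wt{V}$ therefore has a homogeneous $R$-basis $\{b_jt^{-\lambda(j)}\}$. It follows that the $b_j$ with $\lambda(j)\geq\lambda$ form a basis of $F^\lambda$ for each $\lambda$. Taking all or all but one of the coordinates of $\lambda$ very negative, we see that the $b_j$ form a basis of $V$ adapted to each $v_i$.

Now consider all subspaces $\{g\in V\mid v(g)\geq j\}$, where $v$ is any lc place and $j\in\bb{Z}$. We have shown that any finitely many of them are spanned by subsets of a single basis. So there are at most $2^{\dim V}$ of them, and one basis serves for all.
\end{proof}

We call an admissible space $V$ {\bf exhaustible} if there are finitely many lc places $u_i$ such that
\[
V(c):=\{g\in V\mid u_i(g)\geq-c\text{ for all }i\}
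\]
is finite-dimensional for every integer $c$. The {\bf tropicalization} of $g\in\s{K}^\times$ is the function $\tau_g:v\mapsto v(g)$ on the set of lc places. For an integer-valued function $\tau$ on this set, let $V_\tau$ be the space of $g\in V$ with $v(g)\geq\tau(v)$ for all lc places $v$. Let $V_\tau^+$ be the span of the nonzero $g\in V_\tau$ with $\tau_g\neq\tau$.

\begin{thm}\label{Basis}
Every exhaustible admissible space $V$ has a valuatively independent basis. These bases are exactly the unions $\bigcup_\tau\f{B}_\tau$, where each $\f{B}_\tau\subset V_\tau$ is a lift of a basis of $V_\tau/V_\tau^+$.

In particular, let $(X,\Delta)$ be a projective log canonical Calabi--Yau pair, and let $U\subset X$ be the complement of any (possibly empty) union of components of $\lfloor\Delta\rfloor$. Then $H^0(U,\s{O}_U(L))$ has a valuatively independent basis for every Weil divisor $L$.
\end{thm}

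\begin{proof}
Suppose that $\f{B}'$ is a valuatively independent basis of a subspace of $V$ containing $V_\tau$. If $b\in\f{B}'$ occurs in the expansion of $g$, then $\tau_b\geq\tau_g$. Hence $V_\tau$ is spanned by the $b$ with $\tau_b\geq\tau$, and $V_\tau^+$ is spanned by those which also have $\tau_b\neq\tau$. So the elements with $\tau_b=\tau$ lift a basis of $V_\tau/V_\tau^+$. In particular, every valuatively independent basis of $V$ has the stated form.

Conversely, choose lifts $\f{B}_\tau$. Each element of $\f{B}_\tau$ has tropicalization $\tau$. Fix $c$, and let $\f{B}(c)\subset V(c)$ be the union of the $\f{B}_\tau$ with $\tau(u_i)\geq-c$ for all $i$. The space $V(c)$ is admissible, so it has a valuatively independent basis $\f{B}'$ by Lemma \ref{Finite}. By the previous paragraph, $\f{B}(c)$ and $\f{B}'$ have the same number of elements with each tropicalization. Descending induction on the finite poset $\{\tau_b\mid b\in\f{B}'\}$ shows that $\f{B}'$ lies in the span of $\f{B}(c)$. Thus $\f{B}(c)$ is a basis of $V(c)$.

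For each lc place $v$ and integer $j$, the number of $b\in\f{B}(c)$ with $v(b)\geq j$ is the same as for $\f{B}'$. It is therefore the dimension of $\{g\in V(c)\mid v(g)\geq j\}$, and so $\f{B}(c)$ is valuatively independent. Letting $c\to\infty$ proves the first assertion.

The space $H^0(U,\s{O}_U(L))$ is admissible by \S\ref{Places}. It is exhaustible because $X$ is projective: take the $u_i$ to be the components of $X\setminus U$.
\end{proof}

As in \cite{BL}, the tropicalizations of the basis elements, counted with multiplicity, do not depend on the basis.

\begin{eg}
The bound $A_\omega\leq 1$ in the definition of admissibility is needed. Let $\omega=d\log x\wedge d\log y$, and let $V=\{ax+by+c\mid a+b+c=0\}$. This is a complete linear system on the blowup of $\bb{P}^2$ at the point $(1,1)$, whose exceptional divisor has $A_\omega=2$. Toric valuations single out the three lines $a=0$, $b=0$, and $c=0$ in the plane $V$, so $V$ has no valuatively independent basis.
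\end{eg}

\subsection{Lattice points}

Let $(X,D)$ be a projective log canonical pair of dimension $n$ with $D$ reduced and $K_X+D\sim 0$. Suppose that $D$ is given by $z_1\cdots z_n=0$ in local coordinates at some smooth point $x$. Taking the lexicographically least exponent of a power series in $z_1,\ldots,z_n$ defines a valuation $\nu:\s{K}^\times\to\bb{Z}^n$. For a Cartier divisor $L$, let
\[
\Xi(L):=\{\nu(g)\mid 0\neq g\in H^0(X,\s{O}_X(L))\}.
\]
The {\bf Newton--Okounkov body} $\Pi(L)$ is the closure of $\bigcup_{q\geq 1}\frac1q\Xi(qL)$ in $\bb{R}^n$.

\begin{thm}\label{Lattice}
With notation as above:
\begin{enumerate}
\item $\nu$ maps every valuatively independent basis of $H^0(X,\s{O}_X(L))$ bijectively onto $\Xi(L)$.
\item If $\gamma\in\bb{Z}^n$ satisfies $q\gamma\in\Xi(qL)$ for two consecutive positive integers $q$, then $\gamma\in\Xi(L)$.
\item If $L$ is big, then $\Xi(L)$ contains every lattice point in the interior of $\Pi(L)$.
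\end{enumerate}
\end{thm}

The proof of (2) uses the Cartier operator to extract roots of leading monomials, an idea familiar from the theory of Frobenius splitting (cf. \cite{Knu}).

\begin{proof}
(1) Let $\ell$ be a local equation for $L$ at $x$. As $g$ ranges over the nonzero sections, the power series $g\ell$ have finitely many leading exponents $a$. Choose positive integers $w_1,\ldots,w_n$ with $w_n=1$ and $w_i>\sum_{j>i}w_ja_j$ for all $i$ and all such $a$. Then $\langle w,a'\rangle>\langle w,a\rangle$ for every $a'\in\bb{Z}_{\geq 0}^n$ which is lexicographically larger than $a$. The monomial valuation $v$ with weights $w$ is an lc place, and $v(g\ell)=\langle w,\nu(g\ell)\rangle$. If two basis elements had the same $\nu$, some linear combination of them would have larger $\nu$, and hence larger $v$. So the values of $\nu$ on the basis are distinct, and (1) follows.

(2) Take sections $g$ of $qL$ and $g'$ of $(q+1)L$ with values $q\gamma$ and $(q+1)\gamma$. Choose an $n$-form $\omega$ with divisor $-D$, and write $\omega=u\,d\log z_1\wedge\cdots\wedge d\log z_n$, where $u$ is a unit at $x$. Spread out these data, together with a basis as in (1), over a finitely generated $\bb{Z}$-subalgebra of $\kk$. After localizing, we may assume that the geometric fibers are normal and integral, that $\omega$ has divisor $-D$ on them with $D$ reduced, and that the basis restricts to a basis of sections of $L$ on each of them. We also invert the leading coefficients of the finitely many power series involved, so that their values under $\nu$ do not change. Then $\Xi(L)$ is the same on every fiber.

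Pass to a geometric fiber of characteristic $p>q^2$. Write $p=\alpha q+\beta(q+1)$ with $\alpha,\beta\geq 0$. Then $\wt{g}:=g^\alpha g'^\beta$ is a section of $pL$ with $\nu(\wt{g})=p\gamma$. The $z_i$ form a $p$-basis of the function field, so
\[
\wt{g}u=\sum_{a\in\{0,\ldots,p-1\}^n}z^ah_a^p
\]
for unique rational functions $h_a$. The values of the nonzero summands are distinct modulo $p$, so $\nu(h_0)=\gamma$.

The Cartier operator $C$ sends $\wt{g}\omega$ to $(h_0/u)\omega$. It satisfies $C(h^p\eta)=hC(\eta)$, and it preserves the forms with at most simple poles along $D$ \cite[\S 1.3]{BK}. Checking at each prime divisor, we find that $h_0/u$ is a section of $L$. Its value is $\gamma$.

(3) Since $L$ is big, the semigroup $\{(q,\gamma)\mid\gamma\in\Xi(qL)\}$ generates $\bb{Z}^{n+1}$ as a group \cite[Lem. 2.2]{LM}. A semigroup which generates the lattice contains all sufficiently large multiples of any lattice point in the interior of its cone \cite[Thm. 1.6]{KK}. Apply this to $(1,\gamma)$ and use (2).
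\end{proof}

\section{Bases for line bundles on cluster varieties}

We follow the notation of \cite[\S 2]{Man17}. A seed consists of a lattice $N$ with dual $M$, a basis $\{e_i\}_{i\in I}$ of a saturated sublattice, a set $F\subset I$ of frozen indices, and an integral bilinear form with $[e_i,e_i]=0$ for $i\notin F$. The form need not be skew-symmetrizable. Let $K_1\subset N$ be its left kernel. The seed determines two families over tori,
\[
\s{X}^\star\to\Spec\kk[K_1]\qquad\text{and}\qquad\s{A}^\star_{\mathrm{prin}}\to\Spec\kk[N],
\]
with fibers $\s{X}^\star_\phi$ and $\s{A}^\star_t$. The functions on the $\s{A}$-spaces are the upper cluster algebras which \cite[\S 3]{Man17} identifies with Cox rings of the $\s{X}$-spaces.

Let $\s{Y}$ be any of these four spaces. It is covered by an initial torus $T$ and one affine chart $U_i$ for each $i\in I$. For $i\in F$, the chart $U_i$ adds one toric divisor to $T$. For $i\notin F$, it is a torus glued to $T$ by a mutation, which in suitable coordinates has the form
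\begin{align}\label{Mutation}
(x_1,x_2,\ldots,x_n)\mapsto(x_1h^a,x_2,\ldots,x_n).
\end{align}
Here $a\in\bb{Z}$, and $h-1$ is a scalar multiple of a monomial in $x_2,\ldots,x_n$. When $\s{Y}$ is a fiber, we assume that no $h$ vanishes identically, which is the condition for $\s{Y}$ to be irreducible. This is automatic unless one of the monomials is constant on the fibers.

Thus $\s{Y}$ is a smooth integral scheme, possibly non-separated. Since $\Pic(T)=0$, every line bundle on $\s{Y}$ is isomorphic to $\s{O}_{\s{Y}}(L)$ for a divisor $L$ supported on $\s{Y}\setminus T$. Its sections are then Laurent polynomials on $T$, and we write $\Newt(g)$ for the Newton polytope of $g$.

\begin{thm}\label{Cluster}
Let $\s{Y}$ and $L$ be as above, for an arbitrary seed.
\begin{enumerate}
\item $H^0(\s{Y},\s{O}_{\s{Y}}(L))$ has a basis $\f{B}$ such that
\begin{align}\label{Newton}
\Newt\Bigl(\sum_b a_bb\Bigr)=\Conv\bigcup_{a_b\neq 0}\Newt(b)
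\end{align}
for all nonzero finite linear combinations. The polytopes $\Newt(b)$ are distinct. The basis is unique up to rescaling its elements and adding to them linear combinations of elements with strictly smaller polytopes.
\item If $L=0$, then \eqref{Newton} holds in every torus chart. Up to scalars, $\f{B}$ contains every regular function which is a monomial in some torus chart.
\item If $\s{Y}$ is $\s{X}^\star$ or $\s{A}^\star_{\mathrm{prin}}$, then $\f{B}$ can be chosen stable under multiplication by the characters of the base torus. Orbit representatives form a basis of $H^0(\s{Y},\s{O}_{\s{Y}}(L))$ over the coordinate ring of the base. Outside a countable union of proper closed subsets of the base, they restrict to a basis as in (1) on the fiber.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\omega=d\log x_1\wedge\cdots\wedge d\log x_n$ be the invariant form on $T$. It is logarithmic, and its lc places are the toric valuations $\val_u$ for primitive cocharacters $u$. The map \eqref{Mutation} preserves $\omega$. Hence $\omega$ has no zeros on $\s{Y}$, and $V:=H^0(\s{Y},\s{O}_{\s{Y}}(L))$ is admissible. It is exhaustible, since bounding $\val_{\pm u}$ for $u$ in a basis confines the exponents to a finite box.

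(1) The tropicalization of a Laurent polynomial is the support function of its Newton polytope. So \eqref{Newton} is valuative independence, and Theorem \ref{Basis} gives the basis. If two basis elements had the same polytope, a linear combination of them would lose a vertex, contradicting \eqref{Newton}. Thus each $V_\tau/V_\tau^+$ has dimension at most one, and uniqueness follows from Theorem \ref{Basis}.

(2) Every torus chart has invariant form $\omega$, so all of them have the same toric valuations. This gives \eqref{Newton} in each chart. If a regular function is a monomial in some chart, then every basis element in its expansion has the same one-point polytope there, and so is a multiple of it.

(3) Let $Q$ be the character lattice of the base. For $k\in Q$, the unit $z^k$ maps $V_\tau$ and $V_\tau^+$ isomorphically to the corresponding spaces for $\tau+\tau_{z^k}$. This action of $Q$ on the functions $\tau$ is free. We choose $\f{B}_\tau$ for one $\tau$ in each orbit and translate it. By Theorem \ref{Basis}, we get a $Q$-stable valuatively independent basis, and its orbit representatives form a $\kk[Q]$-basis of $V$.

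The module $V$ is the kernel of
\[
\alpha:H^0(T,\s{O}(L))\to\bigoplus_{i\in I}H^0(T\cap U_i,\s{O}(L))\big/H^0(U_i,\s{O}(L)).
\]
These open sets are affine, so the sections on an irreducible fiber over a point $s$ form the kernel of $\alpha\otimes\kk(s)$. The image and cokernel of $\alpha$ are countable increasing unions of finitely generated $\kk[Q]$-modules. For $s$ outside a countable union of proper closed subsets, all these modules are free near $s$. Then $\Tor_1(-,\kk(s))$ vanishes on the image and cokernel, and $\ker(\alpha\otimes\kk(s))=V\otimes\kk(s)$.

Finally, the toric valuations of a fiber correspond to cocharacters $u\perp Q$. Take finitely many orbit representatives with the same value of $\val_u$. Their $u$-initial forms are linearly independent over $\kk[Q]$, because $\f{B}$ is valuatively independent. They therefore remain independent outside a proper closed subset of the base. There are countably many such conditions, and together they give \eqref{Newton} on the fiber.
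\end{proof}

\begin{rmk}
Admissibility allows infinitely many places. So for a skew-symmetrizable seed, the proofs of (1) and (2) also apply to the usual upper cluster algebra, defined using the tori of all mutation equivalent seeds. The resulting basis contains all cluster monomials up to scalars. Whenever valuatively independent theta functions span one of our spaces, they form one of the bases above, and their Newton polytopes are the ones in (1).
\end{rmk}

\begin{rmk}
On a special fiber, the basis in (1) cannot in general be obtained by restriction from the total space. Take $N=\bb{Z}^3$, $I=\{1,2,3\}$, $F=\{3\}$, and the skew-symmetric form with $[e_1,e_2]=0$ and $[e_1,e_3]=[e_2,e_3]=1$. In a regular function on $\s{A}^\star_{\mathrm{prin}}$, the coefficient of $(x_1x_2)^{-1}$ is divisible by $(1+t_1x_3)(1+t_2x_3)$. On the fiber over the identity, however, $(1+x_3)/(x_1x_2)$ is regular. Part (1) applies to this fiber directly and accounts for such extra sections.
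\end{rmk}

\end{document}
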